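\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{co}{Corollary}
\newtheorem{claim}{Claim}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\pf}{\noindent{\bf Proof: \ }}
\newcommand{\eop}{\hfill\vrule height6pt width6pt depth0pt\par\medskip}

\title{The commutator theorem for zero trace matrices with a prescribed normal factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $B$ be a normal $m\times m$ matrix with distinct eigenvalues $b_i$, and let $\Gamma$ be the matrix with entries $1/(b_i-b_j)$ and zero diagonal. Then every $m\times m$ matrix $A$ of trace zero can be written as $A=[UBU^*,C]$ with $U$ unitary and $\|C\|\le Km^{-1}\|\Gamma\|\|A\|$. Apart from the absolute constant $K$, this is best possible for every $B$. In particular, a dimension free bound holds when $B$ is the cyclic shift or $\operatorname{diag}(1/m,2/m,\dots,1)$. Such a bound can be obtained with the spectrum of $B$ in a given compact set if and only if that set has positive analytic capacity.
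\end{abstract}

\section{Introduction}

Every complex $m\times m$ matrix $A$ of trace zero is a commutator $[B,C]=BC-CB$. Johnson, Ozawa and Schechtman \cite{jos} showed that one can have $B$ normal and $\|B\|\|C\|\le K_\e m^\e\|A\|$ in the operator norm. They also considered the harder task of fixing the spectrum of $B$ before $A$ is given. For certain Cantor type subsets of a square they obtained $\|C\|=O(\sqrt m\log^3m)\|A\|$.

{\em What does it cost to prescribe the spectrum of $B$?}

We answer this for every spectrum, up to an absolute factor. For a set $\Lambda\subset\C$ of $m$ points let $\Gamma_\Lambda$ be the matrix indexed by $\Lambda$ with zero diagonal and off diagonal entries $1/(x-y)$, and put
\[
c(\Lambda)=\|\Gamma_\Lambda\|/m.
\]
This is the $L_2$ norm of the Cauchy transform of the uniform probability measure on $\Lambda$. Theorem \ref{thm:main} says that every $A$ of trace zero equals $[B,C]$ with $B$ normal, with spectrum exactly $\Lambda$, and
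\[
\|C\|\le K\,c(\Lambda)\,\|A\|.
\]
It also says that one fixed matrix $A$ requires $\|C\|\ge c(\Lambda)\|A\|$ for all $\Lambda$. Equally spaced points of a segment or a circle have bounded $c(\Lambda)$. So the factor $m^\e$ can be removed from the theorem of \cite{jos}, with a Hermitian or a unitary $B$ which, up to unitary equivalence, depends only on $m$. If the spectrum is only required to lie in a compact set, the best dimension free constant is comparable to the reciprocal of the analytic capacity of that set (Corollary \ref{co:cap}).

The estimate of \cite{jos} was improved to $300e^{9\sqrt{\log m}}$ by Ravichandran and Srivastava \cite{rs}. Recently Shen, Wang and Zhi \cite{swz} and Tran \cite{tr} obtained $\|B\|\|C\|\le K\|A\|$, and Wang \cite{wa} extended this to finite von Neumann algebras. In these results the factors are unrestricted. The proofs in \cite{swz,tr} pass through non unitary similarities, so they do not retain the normality of $B$, and they use the theorem of Marcus, Spielman and Srivastava \cite{mss}.

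Our proof, given in the next section, uses neither these results nor \cite{mss}. Its one outside ingredient is a convexity theorem of Au-Yeung and Tsing \cite{at}, stated below as Theorem \ref{thm:at}. The two corollaries also need Hilbert's inequality \cite{mv} and Tolsa's theorem on analytic capacity \cite{to}. Several devices are borrowed. Joining blocks with separated spectra by Rosenblum's method \cite{ro} is the basic step of \cite{jos}. Keeping the diagonal of an auxiliary positive matrix flat, by a result of Damm and Fa\ss bender \cite{df}, and closing an induction with compressions of small norm, both occur in \cite{swz,tr}. We also use reordering to keep partial sums small (see \cite{ds}), the staircase form of a matrix (see \cite{bpw}) and rounding at a vertex of a polytope, as in \cite{bf}. The extremal matrix is familiar from the Calogero--Moser system \cite{kks}, and Angel and Schechtman \cite{as} used it for the Hilbert--Schmidt version of the problem.

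\section{The main result}

The letter $K$ stands for absolute constants which may change from line to line, and ``bounded'' means bounded by such a constant. All direct sums are orthogonal. We write $\tau$ for the normalized trace, $\|\cdot\|_1$ for the unnormalized trace norm, $P_E$ for the orthogonal projection onto $E$, and $A_E=P_EA|_E$. The matrix with all entries equal to one is denoted by $J$. Note that $c(S)\le c(\Lambda)|\Lambda|/|S|$ for $S\subset\Lambda$.

Claims \ref{cl:basic}--\ref{cl:tree} concern the set $\Lambda$. Claims \ref{cl:tower}--\ref{cl:structure} cut an arbitrary matrix of size $2^n$ into a bounded number of diagonal blocks which can be handled on every $\Lambda$. Claims \ref{cl:six} and \ref{cl:glue} serve to put the blocks together.

Say that $S,S'\subset\C$ are {\em $\eta$-apart} if there is an $\omega$ with $|\omega|=1$ such that $\Rea\omega(x-y)\ge\eta$ for all $x\in S$, $y\in S'$.

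\begin{claim}\label{cl:basic}
Let $m\ge2$.

(i) If $B$ is a normal $m\times m$ matrix with spectrum $\Lambda$ and $[B,C]=J-I$, then $|\Lambda|=m$ and $\|C\|\ge\|\Gamma_\Lambda\|$.

(ii) A disc of radius $t$ contains at most $1+2t\|\Gamma_\Lambda\|$ points of a finite set $\Lambda$.

(iii) If $0<\delta<1$ and $|\Lambda|=m>2/\delta^2$, then $\Lambda$ can be ordered so that any two subsets which have at least $\delta m$ points between them are $\delta^4/(36c(\Lambda))$-apart.
\end{claim}

\pf (i) Write $J=vv^*$. The compression of $[B,C]$ to an eigenspace of $B$ vanishes. Hence the eigenspaces are one dimensional and are spanned by unit vectors $e_x$ with $\langle v,e_x\rangle=1$. In this basis $J$ is again the all ones matrix, so $C$ is $\Gamma_\Lambda$ plus a diagonal matrix and $2\Gamma_\Lambda=C-C^T$.

(ii) If $S$ is the part of $\Lambda$ in a disc with center $z$, then $[\operatorname{diag}(x-z)_{x\in S},\Gamma_S]=J-I$, which has norm $|S|-1$.

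(iii) Rescale so that $c(\Lambda)=1$ and put $\eta=\delta^4/36$. By (ii), at most $m+2m^2\sqrt\eta$ ordered pairs have $|x-y|\le\sqrt\eta$. For any other pair, a uniformly random $\omega$ satisfies $|\Rea\omega(x-y)|\le\eta$ with probability at most $\sqrt\eta$. So for some $\omega$ at most $m+3m^2\sqrt\eta<\delta^2m^2$ pairs satisfy this inequality. Every strip $s\le\Rea\omega z\le s+\eta$ then contains fewer than $\delta m$ points. Order $\Lambda$ by $\Rea\omega x$.
\eop

Next we want sparse subsets $S\subset\Lambda$ with $c(S)\le Kc(\Lambda)$. Put
\[
\varphi_t(z)=(1-e^{-|z|^2/t^2})/z,\qquad \varphi_t(0)=0.
\]
The matrix $(e^{-|x-y|^2/t^2})$ is positive with unit diagonal, so it is a contractive Schur multiplier. Therefore
\begin{equation}\label{eq:smooth}
\|(\varphi_t(x-y))_{x,y\in\Lambda}\|\le2\|\Gamma_\Lambda\|.
\end{equation}
Order the points $z$ of the quadrant $[0,\infty)^2$ by the number $\sum_i(2\xi_i+\xi'_i)4^i$, where $\sum\xi_i2^i$ and $\sum\xi'_i2^i$ are the binary expansions of $\Rea z$ and $\Ima z$ (terminating when possible). This number is an injective Borel function of $z$. We call the order the {\em dyadic order}. It is invariant under multiplication by $2$, and each half open dyadic square is an interval in it.

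\begin{claim}\label{cl:sample}
Let $\mu$ be a compactly supported measure on the quadrant which gives mass at most $3t$ to every disc of radius $t\ge1$. Suppose that the kernel $\varphi_1(x-y)$ defines an operator of norm at most $L$ on $L_2(\mu)$. Let $R_1,\dots,R_N$ be Borel sets of measure one, each entirely preceding the next in the dyadic order, and let $s_i\in R_i$. Then a disc of radius $t\ge1$ meets at most $Kt$ of the $R_i$, and every $\eta$-separated set $S\subset\{s_1,\dots,s_N\}$ satisfies
\[
\|\Gamma_S\|\le L+K+K/\eta.
\]
\end{claim}

\pf At most two of the $R_i$ meet a given dyadic square without being contained in it, and the number contained in it is at most its measure. Covering a disc by four dyadic squares of comparable size gives the first assertion.

By a dyadic partition of unity, $\varphi_1=\sum_{t=1,2,4,\dots}\psi_t$, where $\psi_t$ is supported in $|z|\le2t$, is bounded by $K/t$ and has Lipschitz constant at most $K/t^2$. Take any points $x_i,y_i\in R_i$ and consider the matrix
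\[
\big(|\psi_t(s_i-y_j)-\psi_t(x_i-y_j)|\big)_{i,j}.
\]
Its row sums are bounded, by the first assertion. For the $j$-th column, cover the disc of radius $2t$ about $y_j$ by $Kt^{2/3}$ dyadic squares of side comparable to $t^{2/3}$. At most $Kt^{2/3}$ of the sets $R_i$ which meet the disc fail to lie in one of these squares, and each contributes at most $K/t$. The others, at most $Kt$ in number, contribute at most $Kt^{2/3}/t^2$ each. So the column sums are at most $Kt^{-1/3}$, and by Schur's test the norm is at most $Kt^{-1/6}$.

Summing over $t$, we see that replacing the $s_i$ by the $x_i$ changes $(\varphi_1(s_i-y_j))$ by a matrix of bounded norm. Since $\varphi_1$ is odd, the same holds in the second variable. Thus
\[
\|(\varphi_1(s_i-s_j))-(\varphi_1(x_i-y_j))\|\le K.
\]
Let all the $x_i,y_i$ be independent, with laws $\mu|_{R_i}$. The expectation of the second matrix is the matrix of the given operator compressed to the orthonormal system $1_{R_i}$. Hence $\|(\varphi_1(s_i-s_j))\|\le L+K$. Finally, the entries of $\Gamma_S-(\varphi_1(x-y))_{x,y\in S}$ have modulus at most $\eta^{-1}e^{-|x-y|^2}$, so this matrix has norm at most $K/\eta$ by Schur's test.
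\eop

\begin{claim}\label{cl:tree}
There is an absolute constant $K_0$ with the following property. A set $\Lambda$ of $2^n$ points can be halved, the halves halved again, and so on down to single points, so that every set $S$ which appears has $c(S)\le K_0c(\Lambda)$.

Consequently, for any finite $\Lambda$ and any integer $1\le\rho\le|\Lambda|/2$ there is an $S\subset\Lambda$ with $|S|=\rho$ and $c(S)\le4K_0c(\Lambda)$.
\end{claim}

\pf We may assume that $n\ge1$, that $\Lambda$ lies in the quadrant and that $\|\Gamma_\Lambda\|=1$. In particular $\Lambda$ is $1$-separated. The {\em $t$-clusters} of a set are the components of the graph which joins its points at distance less than $t$. As $t$ varies, any two clusters are nested or disjoint.

To halve a set $S$ we use two perfect matchings of $S$. The first pairs off consecutive points in the dyadic order. For the second, go through all the clusters of $S$ in order of increasing size, and in each one match as many of the still unmatched points as possible. The union of two perfect matchings is bipartite, and we take its two sides as the halves of $S$. By the second matching, a cluster of $p$ points leaves at most $\lceil p/2\rceil$ points in each half. By the first, a set $S$ of generation $j$ (that is, obtained by $j$ halvings) has exactly one point in each of the successive runs of $2^j$ points of $\Lambda$ in the dyadic order.

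Apply Claim \ref{cl:sample} to the measure giving mass $2^{-j}$ to each point of $2^{-j}\Lambda$, with the rescaled runs as the $R_i$. Its hypotheses hold with $L=2$, by Claim \ref{cl:basic}(ii) and (\ref{eq:smooth}) with $t=2^j$. So, for an absolute integer $b$, a disc of radius $2^j$ contains at most $2^b$ points of $S$. The $2^{j-b}$-clusters of $S$ then have at most $2^b$ points, since a connected set of $2^b+1$ points would lie in such a disc. After $b$ more halvings at most one point of each cluster remains. Hence the sets of generation $j$ are $2^{j-2b}$-separated (for $j<b$ this is trivial). Claim \ref{cl:sample}, with $\eta=4^{-b}$, now gives $2^j\|\Gamma_S\|\le K_0$, as required.

For the last statement, pass to a subset of $2^n>|\Lambda|/2$ points, then to one of the sets above with size in $[\rho,2\rho)$, and then to $\rho$ of its points.
\eop

We turn to matrices and first recall the theorem of Au-Yeung and Tsing.

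\begin{thm}\label{thm:at} {\rm\cite{at}.}
Let $H_0,H_1,H_2,H_3$ be Hermitian matrices of size at least $3$. Then the set of triples $(\tr UH_0U^*H_i)_{i=1}^3$, with $U$ unitary, is convex.
\end{thm}

Given operators $X$ and $M\ge0$ on a finite dimensional Hilbert space $V$, call a subspace $E$ {\em fair} if $\tau(X_E)=\tau(X)$ and $\tau(M_E)=\tau(M)$. These are three real conditions. Orthogonal sums and differences of fair subspaces are fair. We use Theorem \ref{thm:at} in the following form.
\begin{quote}
$(*)$ Let $\dim V\ge3$. Suppose that $0\le Q\le I$ has integer trace $k\ge1$, that $\tr QX=k\tau(X)$ and $\tr QM=k\tau(M)$, and that at most $s$ eigenvalues of $Q$, counted with multiplicity, lie in $(0,1)$. Then there is a fair $k$-dimensional $E$ with $\rank(P_E-Q)\le s+3$.
\end{quote}
Indeed, take a $Q$-invariant subspace of dimension between $3$ and $s+3$ containing the eigenvectors for these eigenvalues. There $Q$ is a convex combination of projections of equal rank, and Theorem \ref{thm:at} lets us replace it by one such projection. Taking $Q$ scalar, we see that a fair subspace of dimension at least $3$ has fair subspaces of all smaller positive dimensions.

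Let $e=(e_x)_{x\in\Lambda}$ be an orthonormal basis of $V$, and write $A_{xy}$ and $f_x$ for entries and coordinates in it. Let $C_e(A)$ have zero diagonal and off diagonal entries $A_{xy}/(x-y)$. If $Be_x=xe_x$, then $[B,C_e(A)]$ is the off diagonal part of $A$. Denote by $\ell(A)$ the smallest $L\ge0$ such that, for every $\Lambda$ with $|\Lambda|=\dim V$, every $X$ and every $M\ge0$, there is an orthonormal basis $e$ with
\begin{equation}\label{eq:def}
\begin{gathered}
X_{xx}=\tau(X)\quad\mbox{for all }x\in\Lambda,\\
|\langle C_e(A)f,f\rangle|+\sum_xM_{xx}|f_x|^2\le\big(2\tau(M)+Lc(\Lambda)\big)\|f\|^2\quad\mbox{for all }f\in V.
\end{gathered}
\end{equation}
Our aim is to show that $\ell(A)\le K\|A\|$. In the end only $X=A$ and $M=0$ are needed; the role of $M$ is to absorb errors of bounded trace norm.

A fair plane has an orthonormal basis in which $X$ has constant diagonal, by the Toeplitz--Hausdorff theorem. In that basis the diagonal entries of $M$ are at most $2\tau(M)$. Splitting off fair lines until a plane is left, as in \cite{df}, shows that $\ell(0)=0$. Clearly $\ell$ is unitarily invariant and $\ell(aA+zI)=|a|\ell(A)$.

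If $H$ is Hermitian and block diagonal for a partition of $\Lambda$ into sets $S$, then
\begin{equation}\label{eq:schur}
|\langle C_e(H)f,f\rangle|\le\max_S\|\Gamma_S\|\sum_x|H|_{xx}|f_x|^2.
\end{equation}
To see this, diagonalize each block and note that $C_e(uu^*)=D\Gamma_SD^*$ with $D=\operatorname{diag}(u_x)$, for $u$ supported on $S$. For any operator $T$ put $T^\sharp=|\Rea T|+|\Ima T|$, so that $\tr T^\sharp\le2\|T\|_1$. Using (\ref{eq:def}) with $M+\|\Gamma_\Lambda\|T^\sharp$ in place of $M$, and (\ref{eq:schur}) with the trivial partition, we get
\begin{equation}\label{eq:pert}
\ell(A+T)\le\ell(A)+4\|T\|_1.
\end{equation}
In particular $\ell(A)\le4m\|A\|$ in dimension $m$.

A {\em dyadic projection} on $\C^{2^n}$ is the coordinate projection onto a set of the form $\{p2^i+1,\dots,(p+1)2^i\}$.

\begin{claim}\label{cl:tower}
If the $Q_\nu$ are dyadic projections, then $\ell(\sum a_\nu Q_\nu)\le4K_0\sum|a_\nu|$.
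\end{claim}

\pf Assume $n\ge1$, fix $\Lambda,X,M$, and put
\[
M'=M+2K_0c(\Lambda)\sum_\nu|a_\nu|Q_\nu/\tau(Q_\nu).
\]
We halve $\C^{2^n}$ repeatedly into subspaces which are fair for $X,M'$. Those of generation $j\le n-1$ will have the form $\C^{2^{n-j-1}}\otimes\Pi$ with $\Pi$ a plane in $\C^{2^{j+1}}$. The whole space has this form with $j=0$. If $j<n-1$, write such a subspace as $\C^{2^{n-j-2}}\otimes(\C^2\otimes\Pi)$, compress $X$ and $M'$ to it, and take partial traces over the first factor. Then split the four dimensional space $\C^2\otimes\Pi$ into two planes which are fair for these partial traces.

Match this binary tree of subspaces with the tree of subsets of Claim \ref{cl:tree}. In generation $n-1$, fair planes correspond to pairs of points. Choosing a basis in each plane as above, we get $e$ with $X_{xx}=\tau(X)$ and $M'_{xx}\le2\tau(M')$.

A dyadic projection $Q_\nu$ of rank $2^i$ has the form $P\otimes I_{2^i}$, so it is block diagonal for generation $\max(i-1,0)$. The sets of that generation have at most $2/\tau(Q_\nu)$ points, and hence satisfy $\|\Gamma_S\|\le2K_0c(\Lambda)/\tau(Q_\nu)$. By (\ref{eq:schur}), the left side of the inequality in (\ref{eq:def}) is at most
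\[
\sum_xM'_{xx}|f_x|^2\le\Big(2\tau(M)+4K_0c(\Lambda)\sum|a_\nu|\Big)\|f\|^2.
\]
\eop

We shall reach such matrices from arbitrary ones by halving the space a bounded number of times. A {\em pairing} of $V$ is a decomposition
\[
V=\bigoplus_i(Y_i^+\oplus Y_i^-),\qquad\dim Y_i^+=\dim Y_i^-\in\{1,2\}.
\]
A {\em selection} is a subspace $\bigoplus_iY_i^{\e_i}$ with arbitrary signs $\e_i$. Let $\mathcal B$ be a class of operators closed under unitary equivalence. We say that $A$ {\em reduces to $\mathcal B$} in $0$ steps if $A\in\mathcal B$. It reduces to $\mathcal B$ in $h$ steps if there is a pairing such that, for {\em every} selection $S$, the compression $A_S$ reduces to $\mathcal B$ in $h-1$ steps. Pairings of the summands of a direct sum combine to a pairing of the sum, so steps can be made in several subspaces at the same time. The freedom in the signs is what yields fairness.

\begin{claim}\label{cl:fair}
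Suppose that a contraction $A$ on $V$ reduces to $\mathcal B$ in $h$ steps and $\dim V\ge2^{h+1}$. Then, for all $X$ and $M\ge0$, $V$ is the sum of $2^h$ fair subspaces $E$ of equal dimension such that each $A_E$ is within $Kh$, in trace norm, of a member of $\mathcal B$.
\end{claim}

\pf Take the first pairing and consider $Q=\sum_i(t_iP_{Y_i^+}+(1-t_i)P_{Y_i^-})$ with $0\le t_i\le1$. The equations $\tr QX=\frac12\tr X$ and $\tr QM=\frac12\tr M$ hold when all $t_i=\frac12$. At a vertex of the polytope of solutions, all but three of the $t_i$ are $0$ or $1$. By $(*)$ there are a fair $E$ of half the dimension and a selection $S$ such that $P_E-P_S$ has bounded rank. Then $E\cap S$ has bounded codimension in $E$ and in $S$. If $U:E\to S$ is a unitary which fixes $E\cap S$ pointwise, then $A_E-U^*A_SU$ has bounded rank, and so bounded trace norm. The same applies to $E^\perp$ and the selection $S^\perp$. Continue by induction with $U^*A_SU$ on $E$, and likewise on $E^\perp$. Compressing the earlier errors does not increase their trace norms.
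\eop

Let $H$ be Hermitian, of even size $m$, with eigenvalues $\lambda_1\ge\dots\ge\lambda_m$ and orthonormal eigenvectors $u_i$. The {\em averaging step} for $H$ is the pairing $Y_i^\pm=\C(u_i\pm u_{m+1-i})$, $i\le m/2$. For every selection the new eigenvalues are $(\lambda_i+\lambda_{m+1-i})/2$. Their mean is unchanged. The diameter of the spectrum shrinks by a factor of at least two, because $\lambda_i$ decreases with $i$ while $\lambda_{m+1-i}$ increases. Call $H$ {\em spread} if
\[
\tau(|H-tI|)\ge2^{-8}\operatorname{diam}\sigma(H)\quad\mbox{for all real }t.
\]

\begin{claim}\label{cl:spread}
A spread Hermitian matrix whose size is divisible by $2^{13}$ reduces to the scalars in $13$ steps.
\end{claim}

\pf We may assume that $\tr H=0$ and $\operatorname{diam}\sigma(H)=1$. The upper and lower halves of the list of eigenvalues have means $g$ and $-g$. Taking $t$ to be a median shows that $g\ge2^{-8}$. Make $11$ averaging steps in each half separately. Afterwards the eigenvalues in the two halves are within $\e=2^{-11}$ of $g$ and $-g$ respectively.

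Group them into $p$ quadruples, with two from each half. The means $w_i$ of the quadruples satisfy $|w_i|\le\e$ and $\sum w_i=0$. Order the quadruples so that the partial sums $s_i=w_1+\dots+w_i$ satisfy $|s_i|\le\e$, by always choosing a term whose sign is opposite to that of the current sum. Note that $s_0=s_p=0$.

On the $i$-th quadruple the operator is $H'\oplus H''$, where each summand acts on a plane and has one eigenvalue from each half. For a unitary $U$ from the first plane to the second, put $Y_i^\pm=\{v\pm Uv\}$. Both compressions are equivalent to $\frac12(H'+U^*H''U)$, whose eigenvalues have the form $w_i\pm r(U)$ with $r(U)\ge0$. The two ways of aligning the eigenvectors give $r(U)\ge g-\e$ and $r(U)\le\e$. Since $g\ge6\e$, by connectedness we can choose $U$ with $r(U)=g/2+s_i+s_{i-1}$. The eigenvalues are then
\[
g/2+2s_i\qquad\mbox{and}\qquad-g/2-2s_{i-1}.
\]
So after this step the whole list of eigenvalues is symmetric about zero, and one more averaging step gives the zero matrix.
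\eop

A general Hermitian matrix is far from spread. In the next proof we cut the space into layers of geometrically growing dimension, and make $\Rea A$ spread on each layer by borrowing a subspace from the previous one.

\begin{claim}\label{cl:normal}
A contraction $A$ on a space $V$ of dimension $m=2^n$, $n\ge21$, reduces in $21$ steps to the class of contractions $N\oplus A_0$ with $N$ normal and $A_0$ of size at most $2^{18}$.
\end{claim}

\pf Write $m=d_p$, where $d_j=8^jd_0$ and $d_0\in\{2^{16},2^{17},2^{18}\}$. Let $H=\Rea A$ have eigenvalues $\lambda_1\ge\dots\ge\lambda_m$. For $0\le j<p$ let $G_j^+$ and $G_j^-$ be the spans of the first and of the last $d_j/4$ eigenvectors, and put $\beta_j=\lambda_{d_j/4}$ and $\alpha_j=\lambda_{m+1-d_j/4}$. Set $W_{-1}=0$ and $W_p=V$. For $0\le j<p$ choose successively $W_j$ of dimension $d_j$ containing
\[
G_j^++G_j^-+W_{j-1}+AW_{j-1}+A^*W_{j-1}.
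\]
This is possible since $d_j/2+3d_j/8\le d_j$. The matrix $A$ is block tridiagonal with respect to the spaces $U_j=W_j\ominus W_{j-1}$.

For $j<p$ the spaces $G_j^\pm\cap W_{j-1}^\perp$ lie in $U_j$ and have dimension at least $d_j/8$. In each of them take $d_j/8$ orthonormal eigenvectors of the compression of $H$, and pair the two families. The pairs span orthogonal planes, and the blocks of $H$ between different planes vanish. On each plane the numerical range of $H$ contains $[\alpha_j,\beta_j]$. Choosing one vector from each plane, we get $Z_j\subset U_j$ of dimension $d_j/8$ such that half of the eigenvalues of $H_{Z_j}$ equal $\alpha_j$ and half equal $\beta_j$. Put $Z_{-1}=Z_p=0$ and
\[
F_j=Z_{j-1}\oplus(U_j\ominus Z_j),\qquad0\le j\le p.
\]
Then $V=\bigoplus F_j$, each $\dim F_j$ is a multiple of $2^{13}$ not exceeding $d_j$, and $P_{F_i}AP_{F_j}=0$ for $|i-j|>2$.

We check that $H_{F_j}$ is spread for $j\ge1$. Let $a$ be the midpoint and $s$ the length of $[\alpha_{j-1},\beta_{j-1}]$. Since $U_j\perp G_{j-1}^\pm$, we have $\|(H-aI)P_{U_j}\|\le s/2$. So all four blocks of $(H-aI)_{F_j}$ have norm at most $s/2$, and $\operatorname{diam}\sigma(H_{F_j})\le2s$. On the other hand, for real $t$,
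\[
\|H_{F_j}-tI\|_1\ge\|H_{Z_{j-1}}-tI\|_1\ge sd_{j-1}/16=2^{-8}\cdot2s\cdot d_j.
\]

Apply Claim \ref{cl:spread} in all $F_j$, $j\ge1$, using arbitrary pairings in $F_0$. We keep the name $F_j$ for what is left of each space. Now $\Rea A$ is scalar on every $F_j$, $j\ge1$, and it remains to remove the off diagonal blocks.

The pairs $\{i,j\}$ with $1\le|i-j|\le2$ form four matchings. Fix one matching, and let $H'$ be $\Rea A$ or $\Ima A$. For each $\{i,j\}$ in the matching, the singular value decomposition gives orthonormal bases $(u_r)$ of $F_i$ and $(v_r)$ of $F_j$ with $\langle H'u_r,v_{r'}\rangle=0$ for $r\ne r'$. In unmatched spaces take any orthonormal bases. Pair $\C u_r$ with $\C v_r$ whenever both exist, and pair the remaining basis lines arbitrarily. Every selection is a sum of subspaces of the $F_j$, and in it the blocks of $H'$ along the matching vanish. After eight such steps $A$ is block diagonal. Its blocks with $j\ge1$ have scalar real part, so they are normal.
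\eop

\begin{claim}\label{cl:dyadic}
A normal contraction $N$ of size $2^n$, $n\ge26$, reduces in $26$ steps to the class of operators with $\ell\le48K_0$.
\end{claim}

\pf Let $R\ge2$ be a power of two, and consider a list of complex numbers whose length is divisible by $R$ and whose diameter is $\Delta$. We divide it into classes $0,1,\dots,p$ as follows. Let $g$ be the diameter of the terms not yet used. If $g=0$, they form the last class. Otherwise take a maximal family of disjoint pairs of unused terms at distance greater than $g/2$. Add unused terms until the total first becomes a power of two which is at least $R$, or until no term is left. This is the next class.

All the sizes are multiples of $R$, and all but the last are powers of two. By maximality, the union of the classes $k,\dots,p$ has diameter at most $2^{-k}\Delta$. If a class has size $s>R$ and was formed with $g>0$, then it contains at least $s/4$ of the pairs. For at least $s/8$ of them the difference exceeds $g/4$ in the same coordinate, real or imaginary. The mean distance of that coordinate from any real number is thus at least $g/32$, so the corresponding Hermitian part is spread on the class.

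Do this for the eigenvalues of $N$, with $R=2^{26}$. All steps will be made within the classes, so the operator remains a direct sum over them. In a class of size $R$ make $26$ arbitrary steps; this leaves one dimension, which we regard as a single subclass. In every other class, $13$ steps make the real or the imaginary part scalar, by Claim \ref{cl:spread}. The result is normal, with spectrum on a vertical or horizontal line. Divide its eigenvalues into subclasses $l=0,\dots,p_k$ by the same rule, now with $R=2^{13}$. Then $13$ more steps make the operator scalar on each subclass. Indeed, either the subclass has size $2^{13}$, or it is already scalar, or Claim \ref{cl:spread} applies to its only nonconstant coordinate.

We end with $\sum z_{kl}Q_{kl}$, where the $Q_{kl}$ are mutually orthogonal projections with sum $I$. Put $Q_k=\sum_lQ_{kl}$ and $z_k=z_{kp_k}$. The operator equals
\[
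z_pI+\sum_{k<p}(z_k-z_p)Q_k+\sum_{k\le p}\sum_{l<p_k}(z_{kl}-z_k)Q_{kl}.
\]
Compression does not enlarge the numerical range, so $|z_k-z_p|\le2^{1-k}$ and $|z_{kl}-z_k|\le2^{1-k-l}$. These bounds sum to at most $12$. All the projections in the two sums have ranks which are powers of two. List the ranges of the maximal ones in order of decreasing dimension, and do the same inside each $Q_k$, $k<p$. This gives a basis in which all of them are dyadic, and Claim \ref{cl:tower} applies.
\eop

\begin{claim}\label{cl:structure}
Let $A$ be a contraction on a space $V$ of dimension $2^n$, $n\ge48$. For all $X$ and $M\ge0$, $V$ is the sum of $2^{47}$ fair subspaces $E$ of equal dimension with $\ell(A_E)\le K$.
\end{claim}

\pf Claims \ref{cl:fair} and \ref{cl:normal} give $2^{21}$ fair subspaces, on each of which the compression of $A$ is a normal contraction plus an error of bounded trace norm. Apply Claims \ref{cl:fair} and \ref{cl:dyadic} to these normal contractions, and use (\ref{eq:pert}).
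\eop

The set $\Lambda$ need not have gaps, so some of the blocks will have to be placed on neighboring parts of $\Lambda$. The next claim supplies blocks for which this does no harm.

\begin{claim}\label{cl:six}
Let $\dim V=m\ge24$. For all $A$, $X$ and $M\ge0$, $V$ is a sum of fair subspaces $V_1,\dots,V_6$ such that $\dim V_i=\lfloor m/6\rfloor$ for $i\ge2$ and $P_{V_i}AP_{V_j}$ has bounded rank whenever $|i-j|=1$.
\end{claim}

\pf We may assume $m=6p$, by setting aside a fair subspace of dimension at most $5$ and adding it to $V_1$ at the end. Consider the operators $0\le Q\le I$ which are diagonal in a fixed eigenbasis of $\Rea A$ and have the same traces against $I,X,M$ as $I/2$. A vertex of this polytope has at most four eigenvalues in $(0,1)$. So $(*)$ gives a fair $E$ of dimension $3p$ for which $[P_E,\Rea A]$ has bounded rank. Put $F=E^\perp$ and $Y=P_F(\Ima A)|_E$.

Choose orthonormal bases $(u_i)$ of $E$ and $(v_i)$ of $F$ with $Yu_i\in\C v_i$. Consider those $t\in[0,1]^{3p}$ for which $Q'=\sum t_iu_iu_i^*$ and $Q''=\sum t_iv_iv_i^*$ have the same traces against $I,X,M$ as $P_E/3$ and $P_F/3$ respectively. At a vertex at most seven of the $t_i$ lie in $(0,1)$. Since $YQ'=Q''Y$, applying $(*)$ in $E$ and in $F$ gives fair $p$-dimensional spaces $E_1\subset E$ and $F_1\subset F$ for which $YP_{E_1}-P_{F_1}Y$ has bounded rank. Repeat this for $E\ominus E_1$ and $F\ominus F_1$, with $1/2$ in place of $1/3$.

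We obtain fair decompositions $E=E_1\oplus E_2\oplus E_3$ and $F=F_1\oplus F_2\oplus F_3$ such that both blocks of $A$ between $E_i$ and $F_j$ have bounded rank when $i\ne j$. List the spaces in the order $E_1,F_2,E_3,F_1,E_2,F_3$.
\eop

\begin{claim}\label{cl:glue}
Let $A$ be a contraction on $V$, let $\dim V=m\ge2$ and $0<\delta<1$, and fix $\Lambda,X,M$. Suppose that $V$ is the sum of fair subspaces $V_i$, and that $\Lambda$ is partitioned into sets $\Lambda_i$ with $|\Lambda_i|=\dim V_i\ge\delta m$. Suppose also that for all $i\ne j$ either $\rank P_{V_i}AP_{V_j}\le1/\delta$, or $\Lambda_i$ and $\Lambda_j$ are $\delta/c(\Lambda)$-apart. Then some basis satisfies (\ref{eq:def}) with
\[
L=5\delta^{-4}+\max_i\ell(A_{V_i})\frac{c(\Lambda_i)}{c(\Lambda)}.
\]
\end{claim}

\pf Let $T$ be the sum of the off diagonal blocks of rank at most $1/\delta$. Then $\|T\|_1\le\delta^{-3}$, so $M'=M+\|\Gamma_\Lambda\|T^\sharp$ satisfies
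\[
\tau(M'_{V_i})\le\tau(M)+2\delta^{-4}c(\Lambda).
\]
In each $V_i$ take the basis given by the definition of $\ell(A_{V_i})$ for $\Lambda_i$, $X_{V_i}$ and $M'_{V_i}$, and let $e$ be the union of these bases. Then $X_{xx}=\tau(X)$. By (\ref{eq:schur}), the inequality in (\ref{eq:def}) holds for $T+\bigoplus A_{V_i}$, with $L-\delta^{-4}$ in place of $L$.

There remain at most $\delta^{-2}$ blocks $Y=P_{V_i}AP_{V_j}$. For each of them choose a unimodular $\omega$ with $\Rea\omega(x-y)\ge\delta/c(\Lambda)$ on $\Lambda_i\times\Lambda_j$. With $Be_x=xe_x$ we have
\[
C_e(Y)=\omega\int_0^\infty e^{-s\omega B}Ye^{s\omega B}\,ds,
\]
and so $\|C_e(Y)\|\le c(\Lambda)/\delta$.
\eop

\begin{thm}\label{thm:main}
There is an absolute constant $K$ such that the following hold for every $m\ge2$ and every set $\Lambda\subset\C$ of $m$ points.

(i) For every $m\times m$ matrix $A$ of trace zero there are a normal matrix $B$ with spectrum $\Lambda$ and a matrix $C$ such that
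\[
A=[B,C]\qquad\mbox{and}\qquad\|C\|\le Kc(\Lambda)\|A\|.
\]

(ii) If $A=J-I$, then every representation $A=[B,C]$ with $B$ normal and with spectrum $\Lambda$ has $\|C\|\ge c(\Lambda)\|A\|$.
\end{thm}

\pf Part (ii) follows from Claim \ref{cl:basic}(i), since $\|J-I\|=m-1$. For (i) it suffices to bound $\ell$ on contractions. Indeed, take $X=A$ and $M=0$ in (\ref{eq:def}). Then $A$ has zero diagonal in the basis $e$, so $A=[B,C_e(A)]$, and the norm of $C_e(A)$ is at most twice its numerical radius. So let $A$ be any contraction of size $m$, and fix $\Lambda,X,M$.

We first show that
\begin{equation}\label{eq:q}
\ell(A)\le K(q)\quad\mbox{when }m=6q2^n,
\end{equation}
with $K(q)$ depending only on the positive integer $q$. As $\ell(A)\le4m$, we may assume that $n$ is large. Split each space $V_i$ of Claim \ref{cl:six} into $q$ fair subspaces of dimension $2^n$, and apply Claim \ref{cl:structure} to these. Then $V_i$ is the sum of $r=2^{47}q$ fair subspaces $V_{i,1},\dots,V_{i,r}$ of equal dimension, with $\ell(A_{V_{i,j}})\le K$. List them as
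\[
\begin{gathered}
V_{1,1},V_{2,1},V_{1,2},V_{2,2},\dots,V_{1,r},V_{2,r},\\
V_{3,1},V_{4,1},\dots,V_{3,r},V_{4,r},\quad V_{5,1},V_{6,1},\dots,V_{5,r},V_{6,r}.
\end{gathered}
\]
The blocks of $A$ between neighbors in this list have bounded rank. Order $\Lambda$ by Claim \ref{cl:basic}(iii) with $\delta=1/(6r)$, and cut it into $6r$ consecutive parts of equal size. Parts which are not neighbors have a whole part between them, and each part has $c\le6r\,c(\Lambda)$. Claim \ref{cl:glue}, with a $\delta$ depending only on $q$, gives (\ref{eq:q}).

For general $m$ we use induction. The dimensions left over by (\ref{eq:q}) will be collected in subspaces on which $A$ is nearly scalar, and these will be placed on sparse subsets of $\Lambda$. Fix an absolute integer $k\ge1$ with $80K_02^{1-k}\le1/2$. Let $m$ exceed a large absolute constant $m_0$, and suppose that $\ell\le L$ for all contractions of smaller size. Take $V_1,\dots,V_6$ from Claim \ref{cl:six}. Choose a power of two $d$ with $4^{-k}m/2000<d\le4^{-k}m/1000$, and write
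\[
\dim V_i=6q_id+\rho_i,\qquad d\le\rho_i<7d.
\]
The $q_i$ are bounded positive integers.

Take a fair subspace of $V_i$ of dimension $4^k\rho_i$. On it, $k$ averaging steps for the real part followed by $k$ for the imaginary part reduce $A$ to operators within $2^{1-k}$, in norm, of a scalar. By Claim \ref{cl:fair}, (\ref{eq:pert}) and the induction hypothesis, there is a fair $Z_i\subset V_i$ of dimension $\rho_i$ with
\[
\ell(A_{Z_i})\le2^{1-k}L+K.
\]
The space $V_i'=V_i\ominus Z_i$ is fair, and $\ell(A_{V_i'})\le K$ by (\ref{eq:q}).

Let $i\mapsto i^*$ interchange $1$ with $2$, $3$ with $4$, and $5$ with $6$. Order $\Lambda$ by Claim \ref{cl:basic}(iii) with $\delta=1/20$, and cut it into consecutive parts $\Sigma_1,\dots,\Sigma_6$ with $|\Sigma_i|=6q_id+\rho_{i^*}$. Since $|\Sigma_i|\ge m/6-7m/1000$, each $\Sigma_i$ can be cut into three consecutive pieces of at least $m/20$ points. By Claim \ref{cl:tree}, the middle piece of $\Sigma_{i^*}$ contains a set $S_i$ with
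\[
|S_i|=\rho_i,\qquad c(S_i)\le80K_0c(\Lambda).
\]
Assign $S_i$ to $Z_i$ and $\Sigma_i\setminus S_{i^*}$ to $V_i'$. The latter set has $c\le7c(\Lambda)$.

Any two of these twelve sets have at least $m/20$ points between them, unless they are assigned to $V_i',V_{i+1}'$ or to $V_i',Z_{i^*}$. In both exceptional cases the blocks of $A$ between the two spaces have bounded rank. Hence Claim \ref{cl:glue} applies with an absolute $\delta$ and gives
\[
\ell(A)\le K_1+L/2
\]
with $K_1$ absolute. The induction therefore goes through with $L=\max(2K_1,4m_0)$.
\eop

Repeated eigenvalues are ruled out by Claim \ref{cl:basic}(i), so Theorem \ref{thm:main} accounts for all normal matrices $B$. For Hermitian and unitary ones it takes a simpler form.

\begin{co}\label{co:line}
Let $B$ be a Hermitian or unitary $m\times m$ matrix, $m\ge2$, with simple eigenvalues whose smallest distance is $\delta$. The best constant $\kappa$ such that every $A$ of trace zero equals $[UBU^*,C]$, with $U$ unitary and $\|C\|\le\kappa\|A\|$, satisfies
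\[
\frac1{m\delta}\le\kappa\le\frac K{m\delta}.
\]
In particular $\kappa\le K$ for $B=\operatorname{diag}(1/m,2/m,\dots,1)$ and for the cyclic shift.
\end{co}

\pf It is enough to see that $1/\delta\le\|\Gamma_\Lambda\|\le\pi/\delta$, and the lower bound is clear. For real $\Lambda$ the upper bound is Hilbert's inequality in the form proved by Montgomery and Vaughan \cite{mv}. They also proved that the zero diagonal matrix $(1/\sin\pi(\theta_i-\theta_j))$ has norm at most $1/\delta_0$ if the $\theta_i$ are $\delta_0$-separated modulo $1$. For $\Lambda=\{e^{2\pi\imath\theta_i}\}$ this matrix equals $2\Gamma_\Lambda$ up to diagonal unitary factors, and we can take $\delta_0=\delta/(2\pi)$.
\eop

For a compact $\Omega\subset\C$, let $\kappa_m(\Omega)$ be the infimum of those $\kappa$ for which every $m\times m$ matrix $A$ of trace zero equals $[B,C]$ with $B$ normal, $\sigma(B)\subset\Omega$ and $\|C\|\le\kappa\|A\|$. The analytic capacity $\gamma(\Omega)$ is the supremum of $|f'(\infty)|$ over the analytic functions $f$ on $\C\setminus\Omega$ with $|f|\le1$. We need Tolsa's description of it.

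\begin{thm}\label{thm:tolsa} {\rm\cite{to}; see also \cite[Chapters 4 and 6]{tob}.}
Up to absolute factors, $\gamma(\Omega)$ equals the supremum of $\mu(\Omega)$ over the positive measures $\mu$ on $\Omega$ with the following two properties for all $t>0$: discs of radius $t$ have measure at most $t$, and the kernel $1_{|x-y|>t}/(x-y)$ defines a contraction on $L_2(\mu)$.
\end{thm}

\begin{co}\label{co:cap}
For every compact $\Omega\subset\C$, with $1/0=\infty$,
\[
\frac1{K\gamma(\Omega)}\le\liminf_{m\to\infty}\kappa_m(\Omega)\le\sup_{m\ge2}\kappa_m(\Omega)\le\frac K{\gamma(\Omega)}.
\]
\end{co}

\pf We have $|\varphi_t(z)-1_{|z|>t}/z|\le3t^{-1}e^{-|z|^2/t^2}$. So if every disc has measure at most $a$ times its radius, the operators with these two kernels differ by at most $Ka$ in norm, by Schur's test.

Suppose that $\kappa_m(\Omega)<L$ for infinitely many $m$. Claim \ref{cl:basic}(i) gives $m$-point sets $\Lambda_m\subset\Omega$ with $c(\Lambda_m)\le L$. Let $\mu$ be a weak limit point of their uniform probability measures. By Claim \ref{cl:basic}(ii), discs of radius $t$ have $\mu$-measure at most $2Lt$. By (\ref{eq:smooth}), tested on continuous functions, each continuous kernel $\varphi_t(x-y)$ has norm at most $2L$ on $L_2(\mu)$. Thus $\mu/(KL)$ is admissible in Theorem \ref{thm:tolsa}, which proves the first inequality.

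Conversely, let $\mu\ne0$ be admissible, and translate $\Omega$ into the quadrant. Let $N_0$ be an absolute integer bounding the number of sets which can meet a unit disc in Claim \ref{cl:sample}. Put $N=N_0m$ and $\rho=\mu(\Omega)/N$. The measure $F\mapsto\rho^{-1}\mu(\rho F)$ has mass $N$, has no atoms, and satisfies the hypotheses of Claim \ref{cl:sample} with $L\le K$. Cut $\rho^{-1}\Omega$ along the dyadic order into $N$ sets of measure one, and pick a point in each. A maximal $1$-separated subset of these points has at least $m$ elements; let $S$ consist of $m$ of them. Then $\|\Gamma_S\|\le K$, so $\Lambda=\rho S\subset\Omega$ has
\[
c(\Lambda)\le\frac K{\rho m}=\frac{KN_0}{\mu(\Omega)}.
\]
Theorems \ref{thm:main} and \ref{thm:tolsa} give the last inequality.
\eop

\section{Concluding remarks}

1. The spectra used in \cite{jos} are the sets $\Lambda_n$ of $4^n$ corners in the planar Cantor construction with ratio $\theta=(1-\e)/2$. For a given point of $\Lambda_n$, the points which separate from it at stage $j=0,\dots,n-1$ number $3\cdot4^{n-1-j}$ and lie at distance at least $2\e\theta^j$. By Schur's test, $c(\Lambda_n)\le\e^{-1}\sum_{j<n}(4\theta)^{-j}$. So for each fixed $\e<1/2$ these very sets give a bound independent of $m=4^n$. For $\e=1/2$ they lie in the four corner Cantor set, which has zero analytic capacity \cite{ga}, and by Corollary \ref{co:cap} no such bound holds.

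\medskip

\noindent
2. The eigenvectors of $B$ cannot be prescribed as well. Shen, Wang and Zhi \cite{swz} found zero diagonal matrices $A$ for which every diagonal $B$ gives $\|B\|\|C\|\ge K^{-1}\sqrt{\log m}\,\|A\|$.

\medskip

\noindent
3. The constant produced by our proof is very large, and we do not know the best one. Theorem \ref{thm:main} shows that, up to this constant, $J-I$ is the hardest matrix for the unitary orbit of any normal $B$. We do not know whether this remains true when $B$ is not normal.

\begin{thebibliography}{99}

\bibitem{as} O. Angel and G. Schechtman, The Hilbert--Schmidt version of the commutator theorem for zero trace matrices, Bull. London Math. Soc. 47 (2015), 715--719.

\bibitem{at} Y. H. Au-Yeung and N.-K. Tsing, An extension of the Hausdorff--Toeplitz theorem on the numerical range, Proc. Amer. Math. Soc. 89 (1983), 215--218.

\bibitem{bf} J. Beck and T. Fiala, ``Integer-making'' theorems, Discrete Appl. Math. 3 (1981), 1--8.

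\bibitem{bpw} D. Belti\c t\u a, S. Patnaik and G. Weiss, $B(H)$-commutators: a historical survey II and recent advances on commutators of compact operators, arXiv:1303.4844.

\bibitem{df} T. Damm and H. Fa\ss bender, Simultaneous hollowization, joint numerical range, and stabilization by noise, SIAM J. Matrix Anal. Appl. 41 (2020), 637--656.

\bibitem{ds} K. Dykema and A. Skripka, On single commutators in II$_1$-factors, Proc. Amer. Math. Soc. 140 (2012), 931--940.

\bibitem{ga} J. Garnett, Positive length but zero analytic capacity, Proc. Amer. Math. Soc. 24 (1970), 696--699.

\bibitem{jos} W. B. Johnson, N. Ozawa and G. Schechtman, A quantitative version of the commutator theorem for zero trace matrices, Proc. Natl. Acad. Sci. USA 110 (2013), 19251--19255; arXiv:1202.0986.

\bibitem{kks} D. Kazhdan, B. Kostant and S. Sternberg, Hamiltonian group actions and dynamical systems of Calogero type, Comm. Pure Appl. Math. 31 (1978), 481--507.

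\bibitem{mss} A. W. Marcus, D. A. Spielman and N. Srivastava, Interlacing families II: mixed characteristic polynomials and the Kadison--Singer problem, Ann. of Math. 182 (2015), 327--350.

\bibitem{mv} H. L. Montgomery and R. C. Vaughan, Hilbert's inequality, J. London Math. Soc. (2) 8 (1974), 73--82.

\bibitem{rs} M. Ravichandran and N. Srivastava, Asymptotically optimal multi-paving, arXiv:1706.03737.

\bibitem{ro} M. Rosenblum, On the operator equation $BX-XA=Q$, Duke Math. J. 23 (1956), 263--269.

\bibitem{swz} H. Shen, J. Wang and L. Zhi, A dimension-independent commutator bound, arXiv:2609.09938.

\bibitem{to} X. Tolsa, Painlev\'e's problem and the semiadditivity of analytic capacity, Acta Math. 190 (2003), 105--149.

\bibitem{tob} X. Tolsa, {\em Analytic capacity, the Cauchy transform, and non-homogeneous Calder\'on--Zygmund theory}, Progress in Mathematics 307, Birkh\"auser, 2014.

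\bibitem{tr} T. Tran, Quantum expanders and dimension-free commutator bounds, arXiv:2609.20161.

\bibitem{wa} J. Wang, A uniform commutator bound in finite von Neumann algebras, arXiv:2609.16932.

\end{thebibliography}

\end{document}
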